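\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pm}{\mathcal P}
\newcommand{\Po}{\mathcal P_\bot}
\newcommand{\PH}{\mathcal P_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On Time-Periodic Solutions to the Plane Navier--Stokes Equations with Large Data and the Fluid at Rest at Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Navier--Stokes equations in the plane are considered with a time-periodic force of arbitrary size and period. If the force transfers no net momentum during one period, we show that there is a time-periodic solution that vanishes uniformly at spatial infinity. No symmetry is assumed. We also prove that every time-periodic flow with finite Dirichlet integral in a plane exterior domain has a uniform limit at infinity, and we construct flows past an obstacle in an oscillating stream of arbitrary amplitude.
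\end{abstract}

\section{Introduction}

We study the time-periodic Navier--Stokes problem
\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p&=f&&\text{in }\T\times\Omega,\\
\Div u&=0&&\text{in }\T\times\Omega,
\end{aligned}\right.
\end{equation}
where $\T:=\R/T\Z$, the period $T>0$ is arbitrary, and $\Omega$ is the plane or a plane exterior domain. Our main concern is the condition
\begin{equation}\label{rest}
\lim_{|x|\to\infty}\ \sup_{t\in\T}|u(t,x)|=0.
\end{equation}
Let $\Pm$ denote the average over one period and $\Po:=\mathrm{id}-\Pm$. The \emph{steady part} $v:=\Pm u$ and the \emph{purely oscillatory part} $w:=\Po u$ satisfy
\begin{align}
v\cdot\nabla v-\Delta v+\nabla\Pm p&=\Pm f-\Pm(w\cdot\nabla w),\label{steady}\\
\partial_tw-\Delta w+\nabla\Po p&=\Po(f-u\cdot\nabla u).\label{osc}
\end{align}
\textsc{Kyed} and \textsc{Sauer} \cite{KS} based their theory of linear time-periodic parabolic problems on this splitting. Their central observation is that the purely oscillatory problem is invertible in inhomogeneous spaces on unbounded domains, where the steady problem is not. We use this observation to reduce \eqref{NS}--\eqref{rest} to a new estimate for steady flows.

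\begin{defn}[$D$-solution]
A solution $u$ to \eqref{NS} is called a \emph{$D$-solution} if $u,\partial_tu,\nabla^2u\in L^4_{\mathrm{loc}}(\T\times\Omega)$ and $\nabla u\in L^2(\T\times\Omega)$.
\end{defn}

The existence of steady and time-periodic flows for large data is one of the problems in the list of \textsc{Yudovich} \cite{Yu}. In three dimensions a finite Dirichlet integral controls the velocity at infinity, and there is an extensive time-periodic theory in unbounded domains; see the survey \cite{GK} and, for recent work, \cite{Ao,FT}. In the plane, a field with finite Dirichlet integral can be unbounded, so the condition at infinity may be lost in any approximation procedure. For this reason, time-periodic solutions have been constructed for small data and a nonzero mean velocity at infinity, where the Oseen linearization is available; see \textsc{Galdi} \cite{Ga1,Ga2}. To our knowledge, \eqref{NS}--\eqref{rest} has remained open in the absence of symmetry, even for small, compactly supported, purely oscillatory forces.

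More is known in the steady case. After the work of \textsc{Gilbarg} and \textsc{Weinberger} \cite{GW} and \textsc{Amick} \cite{Am}, it was shown by \textsc{Korobkov}, \textsc{Pileckas} and \textsc{Russo} \cite{KPR} that steady $D$-solutions without forcing converge uniformly at infinity. \textsc{Guillod}, \textsc{Korobkov} and \textsc{Ren} \cite{GKR} constructed steady $D$-solutions in $\R^2$ for all compactly supported forces, and verified \eqref{rest} when the force has integral zero. These results rely on maximum principles for the Bernoulli pressure and the vorticity. Neither principle holds for \eqref{steady}, since the Reynolds force $\Pm(w\cdot\nabla w)$ has unbounded support and no sign.

Our main theorem is the following. Integrals over $\T$ are taken with respect to the normalized measure.

\begin{thm}\label{ThmPlane}
Let $T>0$ and let $f:\T\times\R^2\to\R^2$ be measurable with $(1+|x|)^{2+\kappa}f\in L^\infty$ for some $\kappa>0$. Put
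\[
F:=\int_\T\int_{\R^2}f\,dx\,dt.
\]
If $F=0$, then \eqref{NS}--\eqref{rest} has a $D$-solution in $\Omega=\R^2$. For general $F$, there is a $D$-solution that converges at infinity, uniformly in $t$, to a constant vector $U$ with
\begin{equation}\label{UF}
|U|^2\le C_0\,F\cdot U,
\end{equation}
where $C_0$ is an absolute constant. This solution satisfies $\norm{\nabla u}_2^2\le\int_{\T\times\R^2}f\cdot(u-U)$, and $\Po u$, $\partial_tu$, $\nabla^2\Po u$ belong to $L^q(\T\times\R^2)$ for $2\le q\le4$.
\end{thm}

By the Stokes paradox, the condition $F=0$ is necessary for the linearized problem. It holds for every purely oscillatory force. For time-independent forces, Theorem \ref{ThmPlane} does not require the compact support assumed in \cite{GKR}. The proof depends on a description of arbitrary $D$-solutions at infinity.

\begin{thm}\label{ThmAsymp}
Let $\Omega$ be the plane or a plane exterior domain, and $f\in L^q(\T\times\Omega)$ for all $q\in(1,4]$. For every $D$-solution $u$ to \eqref{NS} there are $u_\infty\in C(\T;\R^2)$ and $R>0$ such that:
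\begin{enumerate}[(i)]
\item $\sup_{t\in\T}|u(t,x)-u_\infty(t)|\to0$ as $|x|\to\infty$.
\item $\Po(u-u_\infty)\in L^q(\T\times\{|x|>R\})$ for all $q>2$.
\item If $\Pm u_\infty\ne0$, then $u-u_\infty\in L^s(\T\times\{|x|>R\})$ for all $s>3$.
\end{enumerate}
\end{thm}

No boundary condition, flux condition or smallness is imposed here. The limit may depend on time because \eqref{NS} is invariant under passage to an oscillating frame. For steady flows without forcing, (i) is the theorem of \cite{KPR} and (iii) follows from a theorem of \textsc{Sazonov} \cite{Sa}.

Our last theorem concerns an obstacle in an oscillating stream.

\begin{thm}\label{ThmObstacle}
Let $\Omega$ be a plane exterior domain with smooth boundary, and $\gamma\in C^\infty(\T;\R^2)$ with $\Pm\gamma=0$. There are $U\in\R^2$ and a bounded $D$-solution to \eqref{NS} with $f=0$ such that
\[
u=0\ \text{ on }\T\times\partial\Omega,\qquad \Po u-\gamma\in L^2(\T\times\Omega),\qquad\lim_{|x|\to\infty}\sup_t|u-\gamma-U|=0.
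\]
If $\Omega=-\Omega$ and $\gamma(t+T/2)=-\gamma(t)$, there is such a solution with $U=0$.
\end{thm}

After a change of frame, the last assertion covers the classical steady streaming problem of a centrally symmetric cylinder oscillating harmonically in a fluid at rest, for every amplitude and frequency.

The proofs proceed as follows. The inverse of $\partial_t$ on purely oscillatory functions bounds $w$ itself, and not only $\nabla w$, in a weighted space. Hence the Reynolds force in \eqref{steady} decays, although only in a weak integral sense. Proposition \ref{PropAnnulus} shows that such decay is enough: the mean values of $v$ on two large concentric circles differ essentially by at most the square root of the Dirichlet integral between them, however large the ratio of the radii. For flows without forcing, estimates of this kind were proved in \cite{GKR}. We control the direction of the mean value by an argument going back to \cite{GW}. The new step concerns its modulus. Up to small errors, the change of the squared modulus is proportional to the flux of vorticity across a ray, and we evaluate this flux with a test function that moves the ray onto a streamline. Neither the pressure nor a maximum principle is needed. Finally, we approximate \eqref{NS} by adding friction and compare the energy lost in the limit with $F\cdot U$. This comparison is the strategy used in \cite{GKR} for invading domains.

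\begin{rem}
For $F\ne0$ we do not show that $U=0$ can be achieved in Theorem \ref{ThmPlane}, and we do not show it in Theorem \ref{ThmObstacle} without symmetry. As far as we know, the corresponding steady questions are open too. Uniqueness is not asserted.
\end{rem}

\section{Preliminaries and Notation}

\subsection{Notation}

We put $G:=\T\times\R^2$, $x^\perp:=(-x_2,x_1)$, $\nabla^\perp:=(-\partial_2,\partial_1)$ and $\curl u:=\partial_1u_2-\partial_2u_1$. For a solenoidal field $u$ with $\omega=\curl u$,
\[
u\cdot\nabla u=\omega u^\perp+\tfrac12\nabla|u|^2,\qquad\Delta u=\nabla^\perp\omega.
\]
Polar coordinates are denoted by $(r,\vartheta)$, with unit vectors $e_r,e_\vartheta$. The norm $\norm{\cdot}_q$ is taken over the whole domain of a function, and $\norm{\cdot}_{q,s}$ is the norm of $L^q(\T;L^s)$. The space $W^{1,2,q}$ consists of the functions $u$ with $u,\partial_tu,\nabla u,\nabla^2u\in L^q$.

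\subsection{Circular Means}

Let $A_y(r,r'):=\{r<|x-y|<r'\}$, and let $\bar g_y(r)$ be the mean of $g$ on the circle $|x-y|=r$. We omit $y$ if $y=0$. For $g\in H^1_{\mathrm{loc}}(\R^2)$, the Cauchy--Schwarz inequality and the scale-invariant Poincar\'e and trace inequalities give
\begin{align}
|\bar g_y(r')-\bar g_y(r)|&\le\sqrt{\log(r'/r)}\,\norm{\nabla g}_{L^2(A_y(r,r'))},\label{M1}\\
|\bar g_y(r)|&\le Cr^{-1}\norm{g}_{L^2(A_y(r,2r))}+C\norm{\nabla g}_{L^2(A_y(r,2r))},\label{M2}\\
\norm{g-\bar g_y(1)}_{L^q(B_R(y))}&\le C_qR^{2/q}\log(2R)\,\norm{\nabla g}_2\qquad(R\ge1,\ 1\le q<\infty),\label{M3}\\
|\bar g_y(|y|/2)-\bar g(|y|)|&\le C\norm{\nabla g}_{L^2(|x|>|y|/4)}.\label{M4}
\end{align}

\subsection{Linear Theory}

We employ the weights $\rho_y(x):=(1+|x-y|^2)^{-1/16}$. Since $\rho_y^2$ is a Muckenhoupt $A_2$ weight, the Helmholtz projection $\PH=\mathrm{id}-\nabla\Delta^{-1}\Div$ extends to the weighted space and satisfies $\norm{\rho_y\PH g}_2\le C\norm{\rho_yg}_2$ uniformly in $y$; see \cite[Chapter V]{St}. We also need the following two results.

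\begin{prop}[{\cite[Section 3.1]{KS}}]\label{PropKS}
For $1<q<\infty$, the operator $\partial_t-\Delta$ maps $\Po W^{1,2,q}(G)$ homeomorphically onto $\Po L^q(G)$.
\end{prop}

This operator is injective on all purely oscillatory tempered distributions, since its symbol $ik+|\xi|^2$ is bounded away from zero for $k\in\frac{2\pi}T\Z\setminus\{0\}$.

\begin{prop}[Wente's lemma \cite{We,CLMS}]\label{PropWente}
If $v:\R^2\to\R^2$ and $\nabla v\in L^2$, there is a continuous function $\phi$ that vanishes at infinity and satisfies $\nabla\phi\in L^2$ and $\Delta\phi=\det\nabla v$.
\end{prop}

\section{The Steady and the Purely Oscillatory Part}

\subsection{The Steady Part in an Annulus}

Let $1\le a<b<\infty$ and $A:=A(a,b)$. In this subsection, $v\in H^2(A)$ is a solenoidal field with zero flux through the circles $|x|=r$, and
\begin{equation}\label{Euler}
v\cdot\nabla v+\nabla\mathfrak p=\Div\mathcal S+h\quad\text{in }A
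\end{equation}
in the sense of distributions. Viscosity is included in the tensor $\mathcal S$. We put $\omega:=\curl v$ and
\[
\delta:=\norm{\nabla v}_{L^2(A)},\qquad H:=\norm{r^{-1/4}\mathcal S}_{L^2(A)}+\norm{r^{-1/8}h}_{L^{4/3}(A)}.
\]
All constants in this subsection are absolute.

\begin{lem}\label{LemAnnulus}
There is $\eta\in(0,\frac15)$ with the following property. If $U\in\R^2$, $M:=|U|>0$, $\delta\le\eta M$ and $|\bar v(r)-U|\le\eta M$ on $[a,b]$, then
\[
|\bar v(b)-\bar v(a)|\le C\delta+Ca^{-1/8}H/M.
\]
\end{lem}

\begin{proof}
By \eqref{M1} we may assume $b\ge4a$, and by a rotation $U=Me_1$.

\emph{Step 1: Preparations.} The Wirtinger and trace inequalities give
\begin{equation}\label{Wirt}
\norm{r^{-1}(v-\bar v)}_2\le\delta,\qquad\frac1{r}\int_{|x|=r}|v-U|\,d\ell\le C\eta M\quad(a\le r\le b).
\end{equation}
Put $k:=1+|v|/M$. The Sobolev inequality yields $\norm{k}_{L^4(A(R,2R))}\le CR^{1/2}$ for $a\le R\le b/2$, and therefore $\norm{r^{-5/8}k}_4\le Ca^{-1/8}$.

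Call $\Theta\in H^2(A)$ \emph{admissible} if $\nabla\Theta$ has compact support in $A$ and
\[
|\nabla\Theta|\le Ckr^{-3/4},\qquad|\nabla^2\Theta|\le Ck^2r^{-3/2}+C\big(|\nabla v|+|\bar v'|\big)M^{-1}r^{-3/4}.
\]
Then $\norm{r^{1/8}\nabla\Theta}_4\le Ca^{-1/8}$ and $\norm{r^{1/4}\nabla^2\Theta}_2\le Ca^{-1/4}$. Testing \eqref{Euler} with $\nabla^\perp\Theta$, we obtain
\begin{equation}\label{flux}
\Big|\int_A\omega\,v\cdot\nabla\Theta\,dx\Big|\le Ca^{-1/8}H.
\end{equation}
Since $\Div v=0$, we have $\partial_rv=\omega e_\vartheta+r^{-1}\partial_\vartheta v^\perp$. Hence $\bar v'$ is the circular mean of $\omega e_\vartheta$, so that
\begin{equation}\label{means}
\frac1{2\pi}\int_0^{2\pi}\omega\,\bar v\cdot e_r\,d\vartheta=\bar v^\perp\cdot\bar v',\qquad
\frac1{2\pi}\int_0^{2\pi}\omega\,\bar v\cdot e_\vartheta\,d\vartheta=\bar v\cdot\bar v'.
\end{equation}
Choose $\chi\in C_0^\infty(a,b)$ with $0\le\chi\le1$, $\chi=1$ on $[2a,b/2]$ and $|\chi^{(j)}|\le Cr^{-j}$ for $j=1,2$. Then
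\begin{equation}\label{errors}
\int_A\frac{|\omega||v-\bar v|}{r}\,dx+M\int_a^b(1-\chi)|\bar v'|\,dr\le CM\delta.
\end{equation}

\emph{Step 2: The direction.} Let $\alpha(r)$ be a continuous argument of $\bar v(r)$, so that $\alpha'=\bar v^\perp\cdot\bar v'/|\bar v|^2$. A radial function with $\Theta'=M^2\chi/(r|\bar v|^2)$ is admissible. From \eqref{flux}--\eqref{errors} we obtain
\begin{equation}\label{dir}
M^2|\alpha(b)-\alpha(a)|\le CM\delta+Ca^{-1/8}H.
\end{equation}

\emph{Step 3: A stream tube.} Let $\nabla\psi=v^\perp$ and $\bar\psi(a)=0$. We have $\nabla(\psi-Mx_2)=(v-U)^\perp$. By \eqref{Wirt}, both the mean and the oscillation of $\psi-Mx_2$ on the circle of radius $r$ are bounded by $C\eta Mr$. We fix $\eta$ so small that $|\psi-Mx_2|\le Mr/10$. Put
\[
s:=\frac{2\psi}{Mr^{3/4}},\qquad\Sigma:=\{x\in A:\ |\vartheta|<\pi/4,\ |s|<1\}.
\]
Then $\pm s>1$ for $\pi/4\le\pm\vartheta\le\pi/2$.

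Let $\Sigma_r$ be the part of $\Sigma$ on the circle of radius $r$, and $|\Sigma_r|$ its length. On the arc $|\vartheta|<\pi/4$, the function $1_{\Sigma}\,v\cdot e_r$ is the arclength derivative of the truncation of $\psi$ at $\pm Mr^{3/4}/2$. Moreover, $\bar v\cdot e_r\ge M/2$ on this arc. Therefore
\[
\tfrac M2|\Sigma_r|\le Mr^{3/4}+|\Sigma_r|^{1/2}\norm{v-\bar v}_{L^2(|x|=r)},
\]
which implies $|\Sigma_r|\le4r^{3/4}+4M^{-2}\norm{v-\bar v}^2_{L^2(|x|=r)}$. By \eqref{Wirt},
\begin{equation}\label{thin}
\int_\Sigma r^{-2}\,dx\le C.
\end{equation}

\emph{Step 4: The modulus.} Fix $\Gamma\in C^\infty(\R)$ with $\Gamma(s)=\pm1$ for $\pm s\ge1$. Define
\[
\Theta_0:=\begin{cases}\vartheta-\pi\Gamma(s),&-\pi/2<\vartheta<\pi/2,\\ \vartheta-\pi,&\pi/4<\vartheta<7\pi/4.\end{cases}
\]
By Step 3 the two formulas agree on both overlaps. Thus $\Theta_0$ is a bounded, single-valued function in $H^2(A)$. On $\Sigma$ we have
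\[
|\nabla s|\le Ckr^{-3/4},\qquad|\nabla^2s|\le C|\nabla v|M^{-1}r^{-3/4}+Ckr^{-7/4},
\]
so $\Theta:=\chi\Theta_0$ is admissible. Since $v\cdot\nabla\psi=0$, we also have $v\cdot\nabla s=-\frac34s\,v\cdot e_r/r$. With $E:=\Sigma\cup A(a,2a)\cup A(b/2,b)$, it follows that
\[
|v\cdot\nabla\Theta-\chi r^{-1}v\cdot e_\vartheta|\le Cr^{-1}|v|\,1_E.
\]
By \eqref{Wirt} and \eqref{thin}, the right-hand side has $L^2$ norm at most $CM$. Hence \eqref{flux}--\eqref{errors} yield
\[
\big||\bar v(b)|^2-|\bar v(a)|^2\big|\le CM\delta+Ca^{-1/8}H.
\]
Together with \eqref{dir}, this proves the lemma.
\end{proof}

The smallness assumptions can be removed.

\begin{prop}\label{PropAnnulus}
For all $r,r'\in[a,b]$,
\[
|\bar v(r)-\bar v(r')|\le C\big(\delta+a^{-1/16}H^{1/2}\big).
\]
\end{prop}

\begin{proof}
Put $\Lambda:=\delta+a^{-1/16}H^{1/2}$. Let $|\bar v|$ attain its maximum $M$ at $r_0$, put $U:=\bar v(r_0)$, and let $N\ge1/\eta$ be a large absolute constant. If $M\le N\Lambda$, the assertion is trivial. Otherwise, let $I\subset[a,b]$ be the maximal interval containing $r_0$ on which $|\bar v-U|\le\eta M$. For $r\in I$, Lemma \ref{LemAnnulus} applied between $r$ and $r_0$ gives
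\[
|\bar v(r)-U|\le C(\Lambda+\Lambda^2/M)\le2C\Lambda<\eta M,
\]
provided $N>2C/\eta$. By continuity $I=[a,b]$, and the assertion follows.
\end{proof}

\subsection{The Purely Oscillatory Part in the Whole Plane}

In this subsection, $\eps\in[0,1]$, $f\in L^{4/3}(G)\cap L^2(G)$, and $u\in W^{1,2,2}_{\mathrm{loc}}(G)$ is a solution to
\begin{equation}\label{NSeps}
\partial_tu+\eps u+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad\Div u=0\quad\text{in }G
\end{equation}
with $\nabla u\in L^2(G)$. If $\eps>0$, we also assume $u\in L^2(G)$. We put $v:=\Pm u$, $w:=\Po u$ and
\[
K:=2+\norm{\nabla u}_2+\sqrt\eps\,\norm u_2+\norm f_{4/3}+\norm f_2,
\]
where the third term is omitted if $\eps=0$. Constants depend only on $T$.

\begin{lem}\label{LemEnstrophy}
We have $\norm{\nabla u}_{\infty,2}+\norm{\nabla^2u}_2+\norm{\nabla u}_4\le C(\norm{\nabla u}_2+\norm f_2)$.
\end{lem}

\begin{proof}
The vorticity $\omega=\curl u$ satisfies $\partial_t\omega+\eps\omega+u\cdot\nabla\omega-\Delta\omega=\curl f$. For $R\ge2$, let $\chi$ be a cut-off function supported in $B_{2R}$ with $\chi=1$ on $B_R$ and $|\nabla\chi|\le C/R$. Put $N:=\chi^2\omega$. Testing with $\chi^4\omega$ gives
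\[
\frac d{dt}\norm{N(t)}_2^2+\norm{\nabla N(t)}_2^2\le C\big(\norm{\omega(t)}_2^2+\norm{f(t)}_2^2\big)+\frac CR\int_{B_{2R}}|u||N|^{3/2}|\omega|^{1/2}\,dx.
\]
Let $\mathcal E:=\norm N_{\infty,2}^2+\norm{\nabla N}_2^2$, so that $\norm N_{6,3}\le C\mathcal E^{1/2}$. We integrate over one period, starting from a time at which $\norm{N(t)}_2\le\norm\omega_2$. H\"older's inequality yields
\[
\mathcal E\le C(\norm\omega_2^2+\norm f_2^2)+CR^{-1}\norm u_{L^2(\T;L^4(B_{2R}))}\,\mathcal E^{3/4}\norm\omega_2^{1/2}.
\]
By \eqref{M3}, the norm of $u$ is $O(R^{1/2}\log R)$. Letting $R\to\infty$, we obtain the desired bound for $\norm\omega_{\infty,2}+\norm{\nabla\omega}_2$. Plancherel's theorem and Ladyzhenskaya's inequality complete the proof.
\end{proof}

We call $u$ \emph{normalized} if $\rho_0w\in L^2(G)$. This is automatic for $\eps>0$. Put $\mu_y:=\sup_t|\bar u_y(t,1)|$.

\begin{lem}\label{LemOsc}
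There is $c\in H^1(\T;\R^2)$ with $\Pm c=0$ and $\rho_0(w-c)\in L^2(G)$. If $u$ is normalized, then
\begin{equation}\label{weq}
(\partial_t+\eps)w=\Delta w+\Po\PH(f-u\cdot\nabla u),
\end{equation}
and for all $y\in\R^2$
\begin{align}
\norm{\rho_yw}_{\infty,2}+\norm{\rho_y\partial_tw}_2&\le CK(K+\mu_y),\label{O1}\\
\mu_y&\le2|\bar v_y(1)|+CK^{3/2},\label{O2}\\
\norm{\rho_y\Pm(f-w\cdot\nabla w)}_{4/3}&\le CK^4(1+|\bar v_y(1)|).\label{O3}
\end{align}
\end{lem}

\begin{proof}
By \eqref{M3} and Lemma \ref{LemEnstrophy}, $\norm{\rho_y(u-\bar u_y(1))}_{\infty,20}\le CK$ and $\norm{\nabla u}_{2,20/9}\le CK$. Hence $g:=\Delta u+\PH(f-u\cdot\nabla u)$ satisfies $\norm{\rho_yg}_2\le CK(K+\mu_y)$. With $g_k$ denoting its Fourier coefficients in time, put
\[
\tilde w:=\sum_{k\in\frac{2\pi}T\Z\setminus\{0\}}\frac{g_k}{ik+\eps}\,e^{ikt}.
\]
The multiplier is square summable uniformly in $\eps$, so $\tilde w$ satisfies \eqref{O1}. The divergence and the curl of $w-\tilde w$ are purely oscillatory and are annihilated by $\partial_t+\eps$. Thus they vanish. For almost every $t$, the field $(w-\tilde w)(t)$ is therefore harmonic. Its $L^2(B_R)$ norm is $O(R^{9/8})$, so it is a constant $c(t)$. We have $c\in H^1(\T)$ because $\partial_tw,\partial_t\tilde w\in L^2_{\mathrm{loc}}$.

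If $u$ is normalized, then $c=0$ since $\rho_0\notin L^2$. This proves \eqref{weq} and \eqref{O1}. By \eqref{M1}, \eqref{M2} and \eqref{O1},
\[
|\bar w_y(t,1)|\le CK\sqrt{\log2L}+CL^{-7/8}K(K+\mu_y)\qquad(L\ge1).
\]
Choosing $L$ to be a sufficiently large multiple of $K^{8/7}$, we obtain \eqref{O2}. Finally,
\[
\norm{\rho_yw}_{\infty,4}\le C\big(\norm{\rho_yw}_{\infty,2}+\norm{\nabla w}_{\infty,2}\big),
\]
and \eqref{O3} follows from H\"older's inequality.
\end{proof}

\subsection{Behavior at Infinity in the Whole Plane}

We keep the setting of the previous subsection, now with $\eps=0$, with $f\in L^q(G)$ for all $q\in(1,4]$, and with $u$ normalized. Constants may depend on $u$ and $f$.

\begin{lem}\label{LemLimit}
The solution $u$ is a bounded $D$-solution and converges at infinity, uniformly in $t$, to a constant $U\in\R^2$. Moreover, $w\in W^{1,2,q}(G)$ for $2\le q\le4$.
\end{lem}

\begin{proof}
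By \eqref{steady}, Proposition \ref{PropAnnulus} applies around any center $y$, with $\mathcal S=\nabla v$ and $h=\Pm(f-w\cdot\nabla w)$. By \eqref{O3}, $H\le C(1+|\bar v_y(1)|)$ on all annuli with inner radius at least $1$. Taking $y=0$ and $a\to\infty$, we see that $\bar v(r)$ has a limit $U$ as $r\to\infty$.

Next, let $1\le a<|y|/2$ and $\delta_y:=\norm{\nabla v}_{L^2(|x|>|y|/4)}$. We use \eqref{M1} on $A_y(1,a)$, Proposition \ref{PropAnnulus} on $A_y(a,|y|/2)$, and \eqref{M4}. This gives
\[
|\bar v_y(1)-\bar v(|y|)|\le C\big(1+\sqrt{\log a}\big)\delta_y+Ca^{-1/16}(1+|\bar v_y(1)|)^{1/2}.
\]
The choice $a=1$ shows that $\bar v_y(1)$ is bounded. Letting $|y|\to\infty$ and then $a\to\infty$, we find $\bar v_y(1)\to U$. Since $\nabla v\in L^4(\R^2)$, Morrey's inequality yields $v(y)\to U$.

By Lemmas \ref{LemEnstrophy} and \ref{LemOsc}, $\norm{u(t)}_{L^{12}(Q)}\le C$ for all unit squares $Q$ and all $t$. Hence
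\[
\int_Q|u\cdot\nabla u|^3\,dx\le C\norm{\nabla u}_{L^4(Q)}^3\le C\norm{\nabla u}_{L^2(Q)}\norm{\nabla u}_{H^1(Q)}^2.
\]
Summing over a grid of squares and integrating in time, we obtain $u\cdot\nabla u\in L^3(G)$. By \eqref{weq} and Proposition \ref{PropKS}, $w\in W^{1,2,3}(G)$. By the parabolic Sobolev embedding, $w$ is continuous and vanishes uniformly at infinity. Thus $u$ is bounded and $u\cdot\nabla u\in L^2\cap L^4$. A second application of Proposition \ref{PropKS} gives $w\in W^{1,2,q}(G)$ for $2\le q\le4$. Interior estimates for the Stokes system give $\nabla^2v\in L^4_{\mathrm{loc}}$.
\end{proof}

\begin{lem}\label{LemWake}
If $U\ne0$, then $u-U\in L^s(G)$ for all $s>3$, and
\begin{equation}\label{energy}
\norm{\nabla u}_2^2=\int_Gf\cdot(u-U).
\end{equation}
\end{lem}

\begin{proof}
We may assume $U=Me_1$ with $M>0$ and, since $u$ is bounded, $s<6$. By Lemma \ref{LemLimit}, $h_0:=\PH\Pm(f-w\cdot\nabla w)$ lies in $L^q(\R^2)$ for $1<q\le4$, and
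\[
v\cdot\nabla v-\Delta v+\nabla\mathfrak p=h_0
\]
with $\nabla\mathfrak p\in L^2$ and $\Delta\mathfrak p=2\det\nabla v$. By Proposition \ref{PropWente}, $\mathfrak p$ is continuous and has a limit at infinity. We choose the additive constant so that $\Phi:=\mathfrak p+\frac12|v|^2$ vanishes at infinity. With $\omega:=\curl v\in H^1(\R^2)$,
\begin{equation}\label{Bern}
\omega v^\perp=\nabla^\perp\omega-\nabla\Phi+h_0,\qquad-\Delta\Phi+v\cdot\nabla\Phi=g:=v\cdot h_0-\omega^2,
\end{equation}
and $g\in L^q$ for $1<q\le2$.

\emph{Step 1: $\Phi\in L^s$.} Let $m:=s/3\in(1,2)$. For $\lambda,\nu>0$, put $\Psi:=(|\Phi|-\nu)_+$, which has compact support, and
\[
\beta(\Phi):=(\Psi+\lambda)^m-\lambda^m-m\lambda^{m-1}\Psi.
\]
For $\tau\in\R$, let $\theta(x_1):=2-\tanh(M(x_1-\tau)/8)$. Testing the second equation in \eqref{Bern} with $\beta'(\Phi)\theta$ gives
\[
\int\beta''(\Phi)|\nabla\Phi|^2\theta+\int\beta(\Phi)(-v_1\theta'-\theta'')=\int\beta'(\Phi)\,g\,\theta.
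\]
Outside a fixed ball we have $v_1\ge M/2$, and hence $-v_1\theta'-\theta''\ge\frac M4|\theta'|$. Inside this ball the second integrand is bounded. Letting $\lambda\to0$, we find that $N:=\Psi^{m/2}$ satisfies
\[
X:=\norm{\nabla N}_2^2+\sup_\tau\int_{\tau<x_1<\tau+1}N^2\,dx\le C+C\norm g_q\norm N_6^{2-2/m},\qquad q:=\frac{3m}{2m+1}\in(1,2),
\]
uniformly in $\nu$. The trace inequality gives $\sup_{x_1}\int N^2\,dx_2\le CX$. Applying the one-dimensional inequality $\norm\phi_6^6\le\norm\phi_2^4\norm{\phi'}_2^2$ in the variable $x_2$, we obtain $\norm N_6^2\le CX$. Thus $\norm N_6\le C$, and $\nu\to0$ yields $\Phi\in L^s$.

\emph{Step 2: $v-U\in L^s$.} The field $\sigma:=\big(\frac12(v_1^2-v_2^2-M^2),\,v_1v_2\big)$ vanishes at infinity and satisfies $(\Div\sigma,\curl\sigma)=\omega v^\perp$. We have $\omega,\Phi\in L^s$ and $h_0\in L^{2s/(2+s)}$. By \eqref{Bern} and the Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities, some field in $L^s$ has the same divergence and curl as $\sigma$. The difference is harmonic, and it is zero by the mean value property. Thus $\sigma\in L^s$. Since $2|\sigma|=|v-U||v+U|$, we obtain $v-U\in L^s$. As $w\in L^2\cap L^\infty$, we conclude $u-U\in L^s(G)$.

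\emph{Step 3: The energy equality.} Put $z:=u-U\in L^4(G)$. Let $\zeta\in C_0^\infty(\R^2)$ be radial and equal to $1$ near the origin, and let $J_n$ be the spatial Fourier multiplier with symbol $\zeta(\xi/n)-\zeta(n\xi)$. Then $J_nz\in L^2(G)$ because $\nabla z\in L^2(G)$. Every term in \eqref{NS} lies in $L^2(G)$, so we may test with the solenoidal field $J_n^2z$ and obtain
\[
\norm{\nabla J_nz}_2^2=\int_G(f-z\cdot\nabla z)\cdot J_n^2z.
\]
Here $f-z\cdot\nabla z\in L^{4/3}$ and $J_n^2z\to z$ in $L^4$. Moreover, a cut-off argument shows $\int_G(z\cdot\nabla z)\cdot z=0$, since $R^{-1}\int_{\T\times B_{2R}}|z|^3\le CR^{-1/2}\norm z_4^3$. This proves \eqref{energy}.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{ThmPlane}]
\emph{Step 1: Approximation.} For $0<\eps<1$, problem \eqref{NSeps} has a solution $u_\eps\in W^{1,2,2}(G)$. This follows from the classical Galerkin construction \cite[Chapter 4, Section 6]{Li}, with friction in place of the Poincar\'e inequality. Indeed, the Galerkin approximations satisfy
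\[
\tfrac d{dt}\norm{u(t)}_2^2+\eps\norm{u(t)}_2^2+2\norm{\nabla u(t)}_2^2\le\eps^{-1}\norm{f(t)}_2^2,
\]
so Brouwer's theorem provides periodic ones, and local compactness gives a periodic Leray--Hopf solution. By uniqueness for the two-dimensional initial-value problem, it agrees with the global strong solution issuing from a time at which it lies in $H^1$. It satisfies
\begin{equation}\label{energyeps}
\norm{\nabla u_\eps}_2^2+\eps\norm{u_\eps}_2^2=\int_Gf\cdot u_\eps.
\end{equation}

\emph{Step 2: Uniform bounds.} Let $K$ and $\mu_0$ refer to $u_\eps$. Put $v_\eps:=\Pm u_\eps$, $w_\eps:=\Po u_\eps$ and $m_\eps:=|\bar v_\eps(1)|$. Then $v_\eps$ solves \eqref{Euler} with $\mathcal S=\nabla v_\eps$ and $h=\Pm(f-w_\eps\cdot\nabla w_\eps)-\eps v_\eps$. By H\"older's inequality,
\[
\eps\norm{r^{-1/8}v_\eps}_{L^{4/3}(B_{1/\eps})}\le C\eps^{5/8}\norm{v_\eps}_2\le CK.
\]
In view of \eqref{O3}, we have $H\le CK^4(1+m_\eps)$ on $A(1,1/\eps)$. We apply Proposition \ref{PropAnnulus} on $A(a,1/\eps)$ and \eqref{M2} with $r=1/\eps$. For $1\le a<1/\eps$, this yields
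\begin{equation}\label{key}
|\bar v_\eps(a)|\le C_1\norm{\nabla v_\eps}_{L^2(|x|>a)}+Ca^{-1/16}K^2(1+m_\eps)^{1/2}+C\sqrt\eps\,K,
\end{equation}
where $C_1$ is an absolute constant.

If $K^{32}<1/\eps$, we take $a=K^{32}$ in \eqref{key} and use \eqref{M1} on $A(1,a)$. Otherwise we use \eqref{M2} with $r=1/\eps$ and \eqref{M1} on $A(1,1/\eps)$. In both cases
\[
m_\eps\le CK\sqrt{\log K}+C(1+m_\eps)^{1/2}.
\]
Together with \eqref{O2}, this gives $\mu_0\le CK^{3/2}$. By \eqref{M3} and the decay of $f$, the right-hand side of \eqref{energyeps} is at most $C(\mu_0+K)$. Hence $K^2\le CK^{3/2}$, with $C$ depending only on $f$ and $T$. Thus $K$ and $\mu_0$ are bounded independently of $\eps$.

\emph{Step 3: The limit.} By Lemma \ref{LemEnstrophy} and \eqref{O1}, the family $u_\eps$ is bounded in $W^{1,2,2}_{\mathrm{loc}}(G)$. Along a sequence $\eps\to0$, it converges weakly in this space and strongly in $L^2(\T;H^1_{\mathrm{loc}})$. The limit $u$ solves \eqref{NS}, has finite Dirichlet integral, and is normalized by \eqref{O1}. Lemma \ref{LemLimit} provides the asserted regularity and a uniform limit $U$.

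By \eqref{M3}, the integral of $|f||u_\eps|$ over $\T\times\{|x|>R\}$ is at most $CR^{-\kappa}\log(2R)$. Hence \eqref{energyeps} implies
\[
\norm{\nabla u}_2^2\le\limsup_{\eps\to0}\norm{\nabla u_\eps}_2^2\le\int_Gf\cdot u.
\]
If $U=0$, the proof is complete. If $U\ne0$, then \eqref{energy} holds, and the right-hand side equals $\norm{\nabla u}_2^2+F\cdot U$. Subtracting the Dirichlet integrals over $\T\times B_a$, we obtain
\[
\limsup_{\eps\to0}\norm{\nabla v_\eps}^2_{L^2(|x|>a)}\le\norm{\nabla u}^2_{L^2(\T\times\{|x|>a\})}+F\cdot U.
\]
We now let $\eps\to0$ and then $a\to\infty$ in \eqref{key}. The result is $|U|^2\le C_1^2\,F\cdot U$, which is \eqref{UF}. In particular, $U=0$ if $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAsymp}]
First let $\Omega=\R^2$. Take $c$ from Lemma \ref{LemOsc}, and let $X$ be a primitive of $c$. It is periodic because $\Pm c=0$. The field
\[
\tilde u(t,x):=u(t,x+X(t))-c(t)
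\]
solves \eqref{NS} with force $f(t,x+X)$ and pressure $p(t,x+X)+c'\cdot x$. Since $\nabla u\in L^2$, we have $\tilde u-(u-c)\in L^2(G)$, so $\tilde u$ is normalized. Lemmas \ref{LemLimit} and \ref{LemWake} give (i) and (iii) with $u_\infty:=U+c$. They also give $\Po u-c\in L^2\cap L^\infty$, which implies (ii).

Now let $\Omega\supset\{|x|\ge R_0\}$. Let $\phi(t)$ be the flux of $u$ through the circle $|x|=R_0$, and put $\sigma:=x/(2\pi|x|^2)$ and $\omega:=\curl u$. The field $\sigma$ is the gradient of a harmonic function. Therefore $u-\phi\sigma$ solves \eqref{NS} for $|x|>R_0$, with force $f-\phi\omega\sigma^\perp$ and a modified pressure $p_1$. It has zero flux, so $u-\phi\sigma=\nabla^\perp\psi$. We normalize $\psi$ and $p_1$ to have mean zero on $A(R_0,2R_0)$.

Let $\zeta$ be smooth, zero near $\overline{B_{R_0}}$, and equal to $1$ outside $B_{2R_0}$. Then $\nabla^\perp(\zeta\psi)$ is a $D$-solution in the plane with pressure $\zeta p_1$. Its force lies in $L^4(\T\times B_{2R_0})$ and equals $f-\phi\omega\sigma^\perp$ outside this set. As $\phi$ is bounded and $\omega\in L^2$, this force belongs to $L^q(G)$ for $1<q\le2$. Lemma \ref{LemEnstrophy} then gives $\omega\in L^4$ near infinity, so the force belongs to $L^q(G)$ for $1<q\le4$. The whole-plane case applies. Since $\phi\sigma=O(1/|x|)$, assertions (i)--(iii) carry over to $u$.
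\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmObstacle}]
\emph{Step 1: Approximation.} Put $V:=\gamma-\nabla^\perp(\theta\,\gamma\cdot x^\perp)$, where $\theta$ is a Hopf cut-off function of the distance to $\partial\Omega$; see \cite[Chapter 1, Section 7]{Li}. Then $V$ is smooth and solenoidal, vanishes on $\partial\Omega$, and equals $\gamma$ outside a ball $B_{R_0}\supset\partial\Omega$ with $R_0\ge1$. We choose $\theta$ so that $|\int_\Omega(z\cdot\nabla V)\cdot z|\le\frac12\norm{\nabla z}_2^2$ for all $t$ and all solenoidal $z\in H_0^1(\Omega)$. For $0<\eps<1$, consider
\begin{equation}\label{zeq}
\partial_tz+\eps z-\Delta z+(V+z)\cdot\nabla z+z\cdot\nabla V+\nabla p=f_V,\qquad\Div z=0,\qquad z|_{\partial\Omega}=0,
\end{equation}
where $f_V:=\gamma'-\partial_tV+\Delta V-V\cdot\nabla V$ is smooth with bounded support.

The Galerkin construction used above yields a periodic solution $z=z_\eps$. By the classical two-dimensional regularity theory \cite[Chapter 1, Section 6]{Li}, $z\in L^\infty(\T;H^2)$ and $\partial_tz\in L^\infty(\T;L^2)\cap L^2(\T;H^1)$.

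In the symmetric case, $V(t+T/2,-x)=-V(t,x)$. We then use Galerkin spaces invariant under $z(x)\mapsto-z(-x)$, and apply Brouwer's theorem to the composition of this isometry with the evolution over half a period. The resulting solution satisfies $z(t+T/2,-x)=-z(t,x)$.

\emph{Step 2: Bounds in terms of $Z:=2+\norm z_\infty$.} All constants below are independent of $\eps$. Testing \eqref{zeq} with $z$ and with $\partial_tz$ over one period gives
\[
\norm{\nabla z}_2^2+\eps\norm z_2^2\le C,\qquad\norm{\partial_tz}_2\le CZ.
\]
We differentiate \eqref{zeq} in time and test with $\dot z:=\partial_tz$. By Ladyzhenskaya's inequality,
\[
\tfrac d{dt}\norm{\dot z(t)}_2^2+\norm{\nabla\dot z(t)}_2^2\le C\big(1+\norm{\nabla z(t)}_2^2\big)\big(1+\norm{\dot z(t)}_2^2\big).
\]
Gronwall's lemma and periodicity yield $\norm{\dot z}_{\infty,2}+\norm{\nabla\dot z}_2\le CZ$. Put $v:=\Pm z$ and $w:=\Po z$. It follows that
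\[
\norm w_{\infty,2}\le CZ,\qquad\norm{\nabla z}_{\infty,2}^2\le\norm{\nabla z}_2^2+C\norm{\nabla z}_2\norm{\nabla\dot z}_2\le CZ.
\]
We now use the estimate $\norm{\nabla^2z(t)}_2\le C(\norm{\mathcal Az(t)}_2+\norm{\nabla z(t)}_2)$ for the Stokes operator $\mathcal A$ of an exterior domain \cite[Chapter V]{GaB}. It gives $\norm{\nabla^2z}_{\infty,2}\le CZ^{3/2}$, and hence $\norm{\nabla z}_{\infty,4}\le CZ$.

\emph{Step 3: $Z\le C$.} Extend $z$ by zero, and put $L:=\max(R_0,Z^{16})$. For $|x|>R_0$, the field $v$ solves \eqref{Euler} with
\[
\mathcal S=\nabla v-\Pm(w\otimes\gamma),\qquad h=-\Pm(w\cdot\nabla w)-\eps v.
\]
Thus $H\le CZ^2$ on every annulus in this region with radii in $[1,\eps^{-1/2}]$. By \eqref{M2}, the means of $v$ on circles of radius at least $\eps^{-1/2}$ are bounded. Proposition \ref{PropAnnulus} therefore shows that
\[
|\bar v_y(r)-\bar v_y(L)|\le C\qquad\text{whenever }r\ge L\text{ and }A_y(L,r)\subset\{|x|>R_0\}.
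\]
The Poincar\'e inequality and \eqref{M1} give $|\bar v(L)|\le C\sqrt{\log Z}$. For $|y|\ge4L$, we use the annuli $A_y(L,|y|/2)$ and $A(L,|y|)$ together with \eqref{M4}, and obtain $|\bar v_y(L)-\bar v(L)|\le C$. For $|y|<4L$, the same bound follows from the trace inequality in $B_{5L}$. Moreover, $|\bar w_y(t,L)|\le CZ^{1/2}$ by \eqref{M2}.

Morrey's inequality gives $|z(t,y)-\bar z_y(t,Z^{-2})|\le C$, and \eqref{M1} gives
\[
|\bar z_y(t,Z^{-2})-\bar z_y(t,L)|\le C\sqrt{Z\log Z}.
\]
Altogether $Z\le C\sqrt{Z\log Z}$, and so $Z\le C$.

\emph{Step 4: The limit.} The bounds of Step 2 are now uniform. Along a sequence $\eps\to0$, the fields $V+z_\eps$ converge locally to a bounded solution $u$ to \eqref{NS} with $f=0$ and $u|_{\partial\Omega}=0$. The term $\gamma'$ is absorbed into the pressure. We have $\nabla u,\Po u-\gamma\in L^2$ and $\partial_t(u-\gamma),\nabla u\in L^4$. Interior Stokes estimates show that $u$ is a $D$-solution.

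By Theorem \ref{ThmAsymp}, $u$ has a uniform limit $u_\infty$, and $\Po u_\infty=\gamma$ because $\Po u-\gamma\in L^2$. Put $U:=\Pm u_\infty$. In the symmetric case $u_\infty(t+T/2)=-u_\infty(t)$, and hence $U=0$.
\end{proof}

\end{document}
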